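# A crossing lemma for shortest paths and the Bodwin–Vassilevska Williams conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $p$ vertex pairs in an undirected unweighted $n$-vertex graph have an exact distance preserver with $O(n^{2/3}p^{2/3}+n)$ edges, as conjectured by Bodwin and Vassilevska Williams. For polynomially bounded integer weights the same bound holds up to logarithmic factors, and there it matches the lower bound of Coppersmith and Elkin. We also improve the known bounds for directed graphs, including those with arbitrary real weights.

## 1. Introduction

Let $G$ be a simple graph on $n$ vertices with positive edge weights, and let $p$ pairs of vertices, the *demands*, be given. A *distance preserver* is a subgraph in which each demand has the same distance as in $G$. We ignore demands at infinite distance. Coppersmith and Elkin [1] asked how many edges a preserver needs in the worst case.

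### Previous results

**Undirected weighted graphs.** The best known bounds are the upper bound $O(\min\{n+n^{1/2}p,\ np^{1/2}\})$ and the lower bound $\Omega(n^{2/3}p^{2/3}+n)$, both from [1].

**Undirected unweighted graphs.** Bodwin and Vassilevska Williams [2] proved the bound $O(n^{2/3}p^{2/3}+np^{1/3})$ in 2016 and made the following conjecture.

> **Conjecture [2].** In an undirected unweighted graph there is always a distance preserver with $O(n^{2/3}p^{2/3}+n)$ edges.

The open range is $n^{1/2}\ll p\ll n$. The most recent progress is the bound $O(n^{8/9}p^{4/9})$ in this range, due to Chen, Chen, Tan and Yang [3] in November 2026.

**Directed graphs.** The best known bound with weights is $O(\min\{n+n^{2/3}p,\ np^{1/2}\})$ [1, 4]. Without weights, Hoppenworth, Xu and Xu [5] proved $\widetilde O(n^{5/6}p^{2/3}+n)$.

The weighted upper bounds above use only that shortest paths can be chosen *consistently*, so that two paths which both visit $x$ and then $y$ agree in between. They are optimal for consistent path systems [2, 6]. Open Question 1 of [5] asks whether exact preservers can beat consistency.

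### New results

A preserver is *minimal* if no edge can be deleted from it.

**Theorem 1.** Let $G$ be undirected with weights in $\{1,\dots,W\}$. Every minimal distance preserver has
$$O\big(n^{2/3}p^{2/3}\log^{4/3}(2W)+n\log(2W)\big)$$
edges. In particular, taking $W=1$, the conjecture is true.

For integer weights up to $n^{C}$, with any fixed $C\ge2$, this determines the worst-case size up to logarithmic factors (Section 6). For example, at $p=n$ the upper bound for such weights falls from $O(n^{3/2})$ to $\widetilde O(n^{4/3})$.

**Theorem 2.** Directed graphs have distance preservers of the following sizes.

| | weights in $\{1,\dots,W\}$ | arbitrary positive weights |
|---|---|---|
| acyclic | $O\big((n^{2/3}p^{2/3}+n)\log^{4/3}(nW)\big)$ | $O(n^{4/5}p^{3/5}+n)$ |
| general | $O\big((n^{3/4}p^{3/4}+n)\log^{4/3}(nW)\big)$ | $O(n^{5/6}p^{2/3}+n)$ |

For polynomial $W$ and $p=n^a$ with $1/3<a<1$, the lower left entry improves the previous bounds polynomially, even for unweighted graphs. The lower right entry beats consistency for $1/2<a<1$. This answers the question of [5] for directed weighted graphs.

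We obtain no improvement for undirected graphs with arbitrary real weights. We also do not claim that Theorem 1 is tight for $W=1$.

### Method

Chudnovsky, Cizma and Linial [7] certify that a consistent path system is not a system of unique shortest paths by adding rerouting inequalities until all weights cancel. They then show that a graph which is not very sparse contains a subgraph carrying such a certificate. Related certificates appear in Bodwin [8].

We apply this idea to the paths of a minimal preserver. A cancellation around an even cycle shows that, when the paths through its edges run in a common direction, two of them "cross" in a metric sense (Section 2). Two shortest paths can cross only a few times (Section 3). On the other hand, a preserver with too many edges contains a cycle without crossings (Sections 4 and 5).

The outline follows Székely's proof of the Szemerédi–Trotter theorem [9] and the standard sampling proof of the crossing lemma. The cancellation takes the place of planarity.

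## 2. A certificate on even cycles

Let $H$ be a minimal preserver as in Theorem 1. In Sections 2–5, $\operatorname{dist}$ denotes weighted distance in $H$. Fix a shortest path $P_i$ in $H$ for each demand $i$. By minimality, we can give each edge $a$ an *owner*: a demand all of whose shortest paths in $H$ contain $a$.

Put $\Lambda=\log_2(2W)$. Fix $\omega\in\{1,2,4,\dots\}$ with $\omega\le W$. Let $E$ be the set of edges of $H$ with weight in $[\omega,2\omega)$, and let $m=|E|$. There are at most $\Lambda$ choices of $\omega$, so Theorem 1 follows from
$$m=O\big(n+(n^2p^2\Lambda)^{1/3}\big).\tag{1}$$
Divide all weights by $\omega$. Edges of $E$ now have weight in $[1,2)$, and all finite distances are multiples of $1/\omega$.

A *dart* $\alpha$ is an edge of $E$ with an orientation. It has a tail $\alpha^-$, a head $\alpha^+$ and a reverse $\bar\alpha$. Orient the path of its owner so that it traverses $\alpha$ from tail to head. Then:

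- $f_\alpha$ denotes the distance from the first vertex of this path;
- the *ray* $R_\alpha$ is the part of this path from $\alpha^+$ onward.

For darts $\alpha,\beta$ in the same component of $H$, define the *excess*
$$e_\alpha(\beta)=w(\beta)+f_\alpha(\beta^-)-f_\alpha(\beta^+)\ge0 .$$
Then $e_\alpha(\alpha)=0$, and
$$e_\alpha(\beta)>0\quad\text{if }\beta\ne\alpha\text{ and }\beta^+=\alpha^+.\tag{2}$$
Indeed, if the excess were zero, a shortest path to $\beta^-$ followed by $\beta$ and $R_\alpha$ would be a shortest path for the owner of $\alpha$ that avoids $\alpha$.

With $g=f_\alpha-f_\beta$, define
$$\varphi(\alpha,\beta)=e_\alpha(\beta)+e_\beta(\alpha),\qquad \Delta(\alpha,\beta)=g(\beta^-)-g(\alpha^-).$$
Both quantities are symmetric in $\alpha$ and $\beta$. For any dart $\gamma$ in the same component,
$$g(\gamma^+)-g(\gamma^-)=e_\beta(\gamma)-e_\alpha(\gamma).\tag{3}$$

**Lemma 3.** Take a closed walk of even length $N\ge4$ whose edges are distinct and lie in $E$. Orient its edges alternately forward and backward, giving darts $\alpha_t$ for $t\in\mathbb Z_N$. Then there are indices $s,s'$ at cyclic distance $k\ge2$ such that
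$$\varphi(\alpha_s,\alpha_{s'})>0\quad\text{and}\quad|\Delta(\alpha_s,\alpha_{s'})|\le12k^2\varphi(\alpha_s,\alpha_{s'}).$$

*Proof.* Write $e_{st}=e_{\alpha_s}(\alpha_t)$, and write $\|s-t\|$ for cyclic distance. Let
$$M=\max_{\|s-t\|\ge2}\|s-t\|^2\,\varphi(\alpha_s,\alpha_t).$$
The values of $f_{\alpha_s}$ telescope around the walk. Hence, for every $s$,
$$\sum_t(-1)^te_{st}=\sum_t(-1)^tw(\alpha_t)=:\eta .$$

Put $A_s=e_{s,s-1}+e_{s,s+1}$. One of $\alpha_{s\pm1}$ has the same head as $\alpha_s$, so $A_s>0$ by (2). The terms $e_{st}$ with $\|s-t\|\ge2$ sum to at most $2M\sum_{k\ge2}k^{-2}\le2M$. Therefore
$$A_s+(-1)^s\eta\le2M .$$
Adding this inequality for $s$ and $s+1$ cancels the weights and gives $0<A_s+A_{s+1}\le4M$. So $M>0$, and $\sum_te_{st}\le6M$ for every $s$.

By (3), each function $f_{\alpha_s}-f_{\alpha_{s'}}$ varies by at most $12M$ on the walk. A pair attaining $M$ therefore has the required properties. ∎

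## 3. Parallel darts and crossings

Let $r$ be a positive integer.

- Two edges of $E$ are *$r$-near* if any two of their endpoints are at distance at most $3r$.
- Darts $\alpha,\beta$ on $r$-near edges *$r$-meet* if there are *witnesses* $x\in R_\alpha$ and $y\in R_\beta$ with
$$\operatorname{dist}(x,y)\le3r,\qquad \operatorname{dist}(\alpha^+,x)\ge100r,\qquad\operatorname{dist}(\beta^+,y)\ge100r.$$
- The darts are *$r$-parallel*, written $\alpha\parallel_r\beta$, if $\alpha,\beta$ $r$-meet and $\bar\alpha,\bar\beta$ also $r$-meet.

Thus parallel darts lie on paths that come close again both far ahead and far behind. The relation is symmetric and is preserved by reversing both darts.

**Lemma 4.** Let $r_1,r_2,r_3\in[r/3,r]$. There are no darts with $\alpha\parallel_{r_1}\beta$, $\ \beta\parallel_{r_2}\gamma$ and $\gamma\parallel_{r_3}\bar\alpha$.

*Proof.* Suppose there are. Write $|x|=\operatorname{dist}(\alpha^+,x)$. All endpoints of the three edges are within distance $3r$ of $\alpha^+$. Let $(\delta_t)_{t\in\mathbb Z_6}$ be the cyclic sequence $\alpha,\beta,\gamma,\bar\alpha,\bar\beta,\bar\gamma$. Since rays lie on shortest paths, each dart $\delta$ in this sequence satisfies
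$$\operatorname{dist}(x,y)\le\big||x|-|y|\big|+6r\qquad(x,y\in R_\delta),$$
$$\operatorname{dist}(x,y)\ge|x|+|y|-6r\qquad(x\in R_\delta,\ y\in R_{\bar\delta}).$$

Consecutive darts of the sequence meet. Choose witnesses $x_t\in R_{\delta_t}$ and $y_t\in R_{\delta_{t+1}}$. Then $\operatorname{dist}(x_t,y_t)\le3r$ and $|x_t|\ge100r/3-3r>30r$.

Shift the indices so that $|x_0|$ is the smallest of the $|x_t|$. The triangle inequality along $x_{-1},y_{-1},x_0,y_0,x_1,y_1$ gives
$$\operatorname{dist}(x_{-1},y_1)\le|x_{-1}|+|x_1|-2|x_0|+27r .$$
The darts $\delta_{-1}$ and $\delta_2$ are reverses of each other, so
$$\operatorname{dist}(x_{-1},y_1)\ge|x_{-1}|+|x_1|-9r.$$
Hence $|x_0|\le18r$, a contradiction. ∎

**Definition.** An ordered pair $(a,b)$ of $r$-near edges is an *$r$-crossing* if one of the following holds.

- **Type I.** No orientations of $a$ and $b$ are $r$-parallel.
- **Type II.** Some orientations $\alpha\parallel_r\beta$ satisfy $\varphi(\alpha,\beta)>0$ and $|\Delta(\alpha,\beta)|\le12r^2\varphi(\alpha,\beta)$.

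This notion is symmetric in $a$ and $b$.

**Lemma 5.** There are $O(r^5\Lambda p^2)$ $r$-crossings.

*Proof.* Fix the owners $i$ of $a$ and $j$ of $b$, possibly equal. We show that they account for $O(r^5\Lambda)$ crossings.

The edges of $E$ on $P_j$ that are $r$-near a given $a$ lie in a subpath of length at most $6r$. Each has weight at least $1$, so there are $O(r)$ of them.

*Type I.* Consider the edges of $E$ on $P_i$ that are $r$-near some edge of $E$ on $P_j$. Let $x'$ and $x''$ be the first and last of their endpoints along $P_i$. Choose $y',y''\in P_j$ within distance $3r$ of $x',x''$ respectively.

All but $O(r)$ of these edges $a$ have both ends at distance at least $110r$ from both $x'$ and $x''$. Take such an $a$, an $r$-near edge $b$ on $P_j$, and an endpoint $u$ of $a$. Put $d'=\operatorname{dist}(u,x')$ and $d''=\operatorname{dist}(u,x'')$. Then
$$\operatorname{dist}(y',y'')\ge d'+d''-6r.$$
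The distances from either end of $b$ to $y'$ and $y''$ differ from $d'$ and $d''$ by at most $6r$. In particular, they are at least $104r$.

If $y'$ and $y''$ were on the same side of $b$ along $P_j$, we would have $\operatorname{dist}(y',y'')\le|d'-d''|+12r$. This would give $\min(d',d'')\le9r$, which is false. So they are on opposite sides. Orienting $a$ toward $x''$ and $b$ toward $y''$ then makes the two darts $r$-parallel. Hence there are $O(r^2)$ crossings of type I.

*Type II.* Fix also the directions of $\alpha$ along $P_i$ and of $\beta$ along $P_j$. There are four choices, and each determines the function $g=f_\alpha-f_\beta$.

Scan along $P_i$ and greedily select type II pairs $(\alpha_1,\beta_1),\dots,(\alpha_T,\beta_T)$ such that $\alpha_{t+1}^+$ lies at least $20r$ beyond $\alpha_t^+$. Each selected pair accounts for $O(r^2)$ pairs, so it suffices to prove $T=O(r^3\Lambda)$.

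We first show that $\beta_{t+1}$ comes strictly after $\beta_t$ on $P_j$. Let $x,y$ witness that $\alpha_t,\beta_t$ meet. Put
$$s=\operatorname{dist}(\alpha_t^+,\alpha_{t+1}^+)\ge20r,\qquad s'=\operatorname{dist}(\alpha_t^+,x)\ge100r.$$
Then $\operatorname{dist}(\beta_{t+1}^+,y)\le|s-s'|+6r$. If $\beta_{t+1}$ did not come strictly after $\beta_t$, we would also have
$$\operatorname{dist}(\beta_{t+1}^+,y)=\operatorname{dist}(\beta_{t+1}^+,\beta_t^+)+\operatorname{dist}(\beta_t^+,y)\ge s+s'-12r .$$
Together these give $\min(s,s')\le9r$, which is false.

The function $g$ is nondecreasing along $P_i$, because $f_\alpha$ increases at unit rate there and $f_\beta$ is 1-Lipschitz. Likewise, $g$ is nonincreasing along $P_j$. Write $\Delta_t=\Delta(\alpha_t,\beta_t)$. By (3),
$$\Delta_t-\Delta_{t+1}\ \ge\ \varphi(\alpha_t,\beta_t)\ \ge\ \frac{|\Delta_t|}{12r^2},$$
and the middle term is positive.

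So the sequence $\Delta_t$ is strictly decreasing. For any $z>0$, at most $12r^2+1$ of its terms lie in $[z,2z)$, and the same holds for $(-2z,-z]$. Every nonzero term satisfies $1/W\le|\Delta_t|\le6r$. Therefore $T=O(r^2\log(6rW))=O(r^3\Lambda)$. ∎

## 4. Cycles that avoid conflicts

The next lemma concerns unweighted graphs. It needs only constant degree, which is why Theorem 1 has no factor of $\log n$. It is in the spirit of Janzer's results on conflict-free cycles [10]. The proof adapts the counting of good paths from [11] and Rosenfeld's counting method [12].

**Lemma 6.** For every $c\ge1$ there is an integer $D\ge1$ with the following property. Let $F$ be a finite nonempty simple graph with all degrees in $[D,cD]$. Let ${\sim_1}\subseteq{\sim_2}\subseteq\cdots$ be symmetric reflexive relations on $V(F)$, such that each vertex is $\sim_r$-related to at most $r^8$ vertices. Then $F$ has a cycle on which $x\not\sim_ry$ whenever $x$ and $y$ are at distance $r\ge1$ along the cycle.

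*Proof.* Suppose there is no such cycle.

Call $u,v$ *$r$-linked* if $x\sim_ry$ for some $x$ within $r/8$ steps of $u$ and some $y$ within $r/8$ steps of $v$. Each vertex is $r$-linked to at most $r^8(2cD)^{r/4}$ vertices. It is $1$-linked only to itself.

Call a walk $v_0\dots v_r$ *good* if, for all $s<t$, the vertices $v_s,v_t$ are not $(t-s)$-linked. Good walks are paths, and their subwalks are good. Let $L_r$ be the maximum number of good walks of length $r$ with a given first and last vertex.

**Step 1: $L_r\le A^{r-1}r^{-11}$, where $A=2^{40}$.**

This is clear for $r=1$. Let $r\ge2$, and let $X=x_0\dots x_r$ and $Y=y_0\dots y_r$ be distinct good walks from $u$ to $v$. We claim that there are $1\le s,t\le r-1$ with
$$x_s\sim_\rho y_t,\qquad\text{where }\rho=\min(s+t,\,2r-s-t)\le r .$$
If the walks share an internal vertex, this follows from reflexivity. Otherwise they form a cycle of length $2r$. By our supposition, two of its vertices are related at their distance along the cycle. These vertices cannot both lie on $X$ or both on $Y$, because the walks are good. This proves the claim.

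Write $\langle t\rangle=\min(t,r-t)$, and let $k=\max(\langle s\rangle,\langle t\rangle)$. If $s,t$ are both at most $r/2$ or both at least $r/2$, then $\rho\le2k$. Otherwise one of $x_s,y_t$ is within $k$ steps of $u$ and the other is within $k$ steps of $v$. Since $u,v$ are not $r$-linked, this forces $k>r/8$. In both cases $x_s\sim_{8k}y_t$.

Say that $X$ *pins* $Y$ if $x_s\sim_{8\langle t\rangle}y_t$ for some $1\le s,t\le r-1$ with $\langle s\rangle\le\langle t\rangle$. We have shown that of any two distinct good walks from $u$ to $v$ of length $r$, one pins the other.

Given $X$ and $t$, there are at most $2\langle t\rangle(8\langle t\rangle)^8$ choices of $y_t$. There are then at most $L_tL_{r-t}$ choices of $Y$. Some walk pins at least half of the others, so
$$L_r\le1+8^9\sum_{1\le t\le r/2}t^9L_tL_{r-t}.$$
By induction, the right side is at most
$$1+8^9A^{r-2}(2/r)^{11}\sum_{t\ge1}t^{-2}\ \le\ 1+2^{39}A^{r-2}r^{-11}\ \le\ A^{r-1}r^{-11}.$$

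**Step 2: there are good walks of every length.**

Let $N_r$ be the total number of good walks of length $r$, so that $N_0>0$. We prove by induction that $N_r\ge(D/2)N_{r-1}$.

There are at least $DN_{r-1}$ ways to extend a good walk of length $r-1$ by one edge. Suppose an extension $v_0\dots v_r$ is not good. Take the least $k$ such that $v_{r-k}$ and $v_r$ are $k$-linked. Then $k\ge2$, and $v_{r-k+1}\dots v_r$ is good.

We count these extensions by choosing, in order, the good walk $v_0\dots v_{r-k}$, the vertex $v_{r-k+1}$, the vertex $v_r$, and the good walk between the last two. The induction hypothesis gives $N_{r-k}\le(2/D)^{k-1}N_{r-1}$. Hence the number of extensions that are not good is at most
$$N_{r-1}\sum_{k\ge2}(2/D)^{k-1}\cdot cD\cdot k^8(2cD)^{k/4}\cdot A^k=N_{r-1}\,\frac{cD^2}{2}\sum_{k\ge2}k^8\theta^k,$$
where $\theta=2A(2c)^{1/4}D^{-3/4}$. For large $D$ this is $O_c(D^{1/2})N_{r-1}$, which is at most $(D/2)N_{r-1}$. This completes the induction.

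Thus the finite graph $F$ contains arbitrarily long paths, a contradiction. ∎

## 5. Proof of Theorem 1

Let $D$ be given by Lemma 6 with $c=2048$, and put $K=256D$. To prove (1), suppose that
$$m\ge C_0n\qquad\text{and}\qquad m^3\ge C_0n^2p^2\Lambda$$
for a sufficiently large absolute constant $C_0$. We derive a contradiction.

### Step 1: sampling

Let $d=\lceil m/n\rceil$. In the graph $(V(H),E)$, split each vertex $x$ into $\lceil\deg(x)/d\rceil$ copies. Distribute its edges among the copies so that each copy has degree at most $d$. The resulting simple graph $H'$ has $m$ edges and at most $3n$ vertices.

We identify the edges of $H'$ with $E$. Nearness, parallelism and crossings keep their meaning from $H$. From now on, "disjoint" means vertex-disjoint in $H'$.

Sample each vertex of $H'$ independently with probability $q=K/d$, and take the induced subgraph. For a sampled vertex $x$, let $c_r(x)$ be the number of $r$-crossings $(a,b)$ of disjoint sampled edges with $x\in a$. Define
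$$\operatorname{load}(x)=\sum_{r\ge1}r^{-7}c_r(x).$$
Two disjoint edges are both sampled with probability $q^4$. By Lemma 5, the expected total load is $O(q^4\Lambda p^2)$.

Simultaneously delete all sampled vertices that have degree greater than $8K$ or load at least $10^{-7}$. Call the remaining graph $F_0$.

Given that an edge is sampled, each of its ends has degree greater than $8K$ with probability at most $1/8$, by Markov's inequality. Each other deleted vertex removes at most $8K$ edges. Hence
$$\mathbb E|E(F_0)|\ \ge\ \tfrac34q^2m-O(Kq^4\Lambda p^2)\ \ge\ \tfrac12q^2m\ \ge\ \tfrac14Kqn .$$
Here we used $q^2\Lambda p^2\le K^2m/C_0$ and $d\le2m/n$.

Since $\mathbb E|V(F_0)|\le3qn$, we can fix an outcome with $|E(F_0)|>(K/16)|V(F_0)|$. Every vertex $x$ of $F_0$ satisfies
$$c_r(x)<(r/10)^7\quad\text{for all }r.\tag{4}$$
In particular, no two disjoint edges of $F_0$ form an $r$-crossing with $r\le10$.

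A graph with more than $\lambda$ edges per vertex has a nonempty subgraph of minimum degree greater than $\lambda$. Applying this after taking a maximum cut, we obtain a bipartite subgraph $F_1\subseteq F_0$ of minimum degree greater than $K/32\ge8$.

### Step 2: choosing a side at each vertex

Any two disjoint $10$-near edges of $F_1$ have $10$-parallel orientations, because they are not a crossing of type I. For each such unordered pair of edges, fix orientations $\alpha\parallel_{10}\beta$. Define a symmetric sign by
$$\sigma(\alpha,\beta)=\sigma(\bar\alpha,\bar\beta)=1,\qquad\sigma(\alpha,\bar\beta)=\sigma(\bar\alpha,\beta)=-1.$$
For three pairwise disjoint, pairwise $10$-near darts,
$$\sigma(\alpha,\beta)\,\sigma(\beta,\gamma)\,\sigma(\gamma,\alpha)=1.\tag{5}$$
Indeed, reversing a dart does not change the product. We may therefore assume that the first two factors are $1$, and then Lemma 4 applies.

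Call an edge of $F_1$ *local* to a vertex $x$ if both its ends are within three steps of $x$ in $F_1$. Any two edges local to $x$ are $10$-near. We use the following fact.

$(*)$ For any set of at most seven vertices, there is an edge of $F_1$ that avoids the set and has both ends within two steps of $x$.

To see this, choose a neighbour of $x$ outside the set, and then a neighbour of that vertex outside the set.

For darts $\alpha,\beta$ of $F_1$ with tail $x$, define
$$\tau(\alpha,\beta)=\sigma(\alpha,\gamma)\,\sigma(\beta,\gamma),$$
where $\gamma$ is any dart that is local to $x$ and disjoint from both. By (5), two disjoint choices of $\gamma$ give the same value. By $(*)$, any two choices are disjoint from a common third choice. So $\tau$ is well defined.

Using one $\gamma$ for three darts with tail $x$ gives $\tau(\alpha,\beta)\tau(\beta,\delta)=\tau(\alpha,\delta)$. Thus the edges at $x$ split into two *sides*, one possibly empty, with $\tau=1$ within each side.

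Choose one side at every vertex, independently and uniformly. Keep an edge if it is chosen at both ends. Some outcome keeps at least a quarter of the edges of $F_1$, and hence more than $K/256=D$ edges per vertex. Pass to a subgraph $F_2$ of minimum degree at least $D$. Its maximum degree is at most $8K=2048D$.

### Step 3: a cycle without crossings

For vertices of $F_2$, put $x\sim_ry$ if $x=y$, or if there are disjoint edges $a\ni x$ and $b\ni y$ of $F_2$ that form an $r'$-crossing for some $r'\le r+1$.

By (4), a vertex is related only to itself when $r\le9$. When $r\ge10$, it is related to at most $1+2r((r+1)/10)^7\le r^8$ vertices.

Lemma 6 therefore gives a cycle $Z$ in $F_2$, which is even because $F_2$ is bipartite. Two edges of $Z$ at cyclic distance $k\ge2$ are disjoint, and they have endpoints at distance $k-1$ along $Z$. Together with (4), this shows:
$$\text{edges of }Z\text{ at cyclic distance }k\ge2\text{ do not form a }\max(k,10)\text{-crossing.}\tag{6}$$

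Orient the edges of $Z$ alternately forward and backward.

**Claim.** Two of these darts at cyclic distance $k\ge2$ are $\max(k,10)$-parallel.

*Proof.* We use induction on $k$. Let $\alpha_0,\dots,\alpha_k$ be consecutive darts of $Z$, lying on the path $x_0\dots x_{k+1}$.

Suppose $k\in\{2,3\}$. By $(*)$, choose a dart $\gamma$ within two steps of $x_2$ that avoids this path. It is local to each of $x_1,\dots,x_k$. For $1\le t\le k$, the darts $\alpha_{t-1}$ and $\alpha_t$ either both leave $x_t$ or both enter it. Their edges lie on the same side at $x_t$. Hence $\sigma(\alpha_{t-1},\gamma)=\sigma(\alpha_t,\gamma)$. It follows that $\sigma(\alpha_0,\gamma)=\sigma(\alpha_k,\gamma)$, and (5) gives $\sigma(\alpha_0,\alpha_k)=1$. So $\alpha_0\parallel_{10}\alpha_k$.

Suppose $k\ge4$. Put $r=\max(k,10)$ and $h=\lfloor k/2\rfloor$. By induction, $\alpha_0$ is parallel to $\alpha_h$ and $\alpha_h$ is parallel to $\alpha_k$, with parameters in $[r/3,r]$.

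The path has weight less than $2(k+1)\le3r$, so its first and last edges are $r$-near. By (6), they are not an $r$-crossing of type I. Thus $\alpha_k\parallel_r\alpha_0$ or $\alpha_k\parallel_r\bar\alpha_0$. Lemma 4 excludes the second possibility. ∎

The cycle $Z$ corresponds to a closed walk with distinct edges in $H$. Lemma 3 gives two of its darts, at cyclic distance $k\ge2$, with $\varphi>0$ and $|\Delta|\le12k^2\varphi$. By the Claim, they form a $\max(k,10)$-crossing of type II. This contradicts (6), and proves (1) and Theorem 1. ∎

## 6. Tightness for polynomial weights

We recall a standard grid form of the lower bound of [1], to show that it needs only small integer weights.

Take the vertex set $\{0,\dots,\ell\}\times\{1,\dots,2\ell d\}$. For $0\le s<d$, join $(t,x)$ to $(t+1,x+s)$, whenever both exist, by an edge of weight $\ell d^2+s^2$. The demands are the pairs $(0,x),(\ell,x+\ell s)$ with $1\le x\le\ell d$ and $0\le s<d$.

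The straight path for a demand has weight less than $(\ell+1)\ell d^2$. So every shortest path has exactly $\ell$ edges, and strict convexity of $s^2$ makes the straight path the only one. These paths are edge-disjoint.

Thus $n=\Theta(\ell^2d)$ and $p=\ell d^2$, all weights are at most $2p$, and every preserver has at least $\ell^2d^2=\Theta(n^{2/3}p^{2/3})$ edges. Up to constant factors, the choices of $\ell$ and $d$ cover the range $n^{1/2}\le p\le n^2$. A single long path gives the lower bound $\Omega(n)$.

## 7. Proof of Theorem 2

The reductions in Sections 7.1 and 7.3 are due to Hoppenworth, Xu and Xu [5]. We include proofs in order to keep track of the weights.

### 7.1 Acyclic graphs with integer weights

Number the vertices $1,\dots,n$ in topological order. Let $B$ be $n$ times the largest weight. Add $B(v-u)$ to the weight of each edge $uv$, and forget the directions.

Every directed $s$–$t$ path gains exactly $B(t-s)$. A path that uses an edge backward gains at least $2B$ more. So the shortest paths of all demands are unchanged. The new weights are at most $2n^2W$, and Theorem 1 gives the stated bound.

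The reduction also works for real weights. It therefore transfers the bound $O(n+n^{1/2}p)$ of [1] to acyclic graphs.

### 7.2 Acyclic graphs with real weights

Take a minimal preserver, with paths $P_i$ and owners as in Section 2. Keep the topological numbering. For $L=1,2,4,\dots$, let $E_L$ be the set of its edges $uv$ with $L\le v-u<2L$, and let $m_L=|E_L|$. Each path has at most $n/L$ such edges, so $m_L\le pn/L$.

A *square* consists of four edges $uv,uv',u'v,u'v'$ of $E_L$, where $u\ne u'$ and $v\ne v'$. Call $(uv,u'v')$ a *swap pair* if these edges lie in a square and
$$w(uv')+w(u'v)\le w(uv)+w(u'v').$$
Every square contains a swap pair, and a swap pair determines its square.

Fix owners $i,j$. We claim that they have no two swap pairs $(a_1,b_1)$ and $(a_2,b_2)$ with $a_2$ after $a_1$ on $P_i$ and $b_2$ after $b_1$ on $P_j$. Otherwise, use the two squares to exchange the middle portions of $P_i$ and $P_j$. Adding the two swap inequalities shows that the total length does not increase, so both new paths are shortest. But the new path for $i$ avoids $a_1$, contradicting ownership.

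The tails of the two edges in a swap pair differ by less than $2L$. If the tail of $a_2$ exceeded that of $a_1$ by at least $4L$, we would therefore have the forbidden order. Also, the tails of the edges of $E_L$ on one path are at least $L$ apart. Hence each pair of owners has $O(1)$ swap pairs, and there are $O(p^2)$ squares.

Suppose $m_L\ge3n\sqrt L$. By convexity, at least $m_L^2/(3n)\ge3nL$ pairs of edges in $E_L$ share a head. The tails of such a pair differ by less than $L$, so there are at most $nL$ possible pairs of tails. By convexity again, there are $\Omega(m_L^4/(n^3L))$ squares. In all cases, therefore,
$$m_L=O\Big(\min\big\{pn/L,\ \ nL^{1/2}+n^{3/4}p^{1/2}L^{1/4}\big\}\Big).$$

Summing the geometric series over $L$ gives $O(np^{1/3}+n^{4/5}p^{3/5})$ edges. For $p\ge n^{3/4}$ the second term dominates. For $p\le n^{3/4}$, use the bound $O(n+n^{1/2}p)$ instead. In both cases we obtain $O(n^{4/5}p^{3/5}+n)$.

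### 7.3 General directed graphs

Perturb the weights so that all shortest paths are unique and are also shortest for the original weights. For integer weights, replace each $w$ by $n^6w+\xi$, with independent uniform $\xi\in\{1,\dots,n^5\}$. By the isolation lemma [13], each vertex pair has a tie with probability at most $n^{-3}$, so some outcome has no ties.

Let $H$ be the union of the demand paths $P_1,\dots,P_p$, and let $m$ be its number of edges. Assign each edge to one path containing it. Put $d=m/(2n)$. We may assume $d\ge2$.

At least $m/2$ edges enter vertices of in-degree at least $d$. So some demand path $\pi$ contains a set $S$ of $\ell=\lceil m/(2p)\rceil$ such vertices.

Let $S_j$ be the set of $x\in S$ that $P_j$ enters by an edge which is assigned to $j$ and does not lie on $\pi$. Then $\sum_j|S_j|\ge\ell(d-1)$.

The path $P_j$ visits $S_j$ in the reverse of its order on $\pi$. Indeed, if $y$ preceded $x$ on both paths, uniqueness would force $P_j$ to enter $x$ along $\pi$.

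Form an acyclic graph on $S$ as follows. For each $j$, join consecutive vertices $y,x$ of $S_j$, in their order on $P_j$, by an edge of weight $\operatorname{dist}_G(y,x)$. Such an edge determines $j$, because the last edge of the shortest $y$–$x$ path in $G$ is assigned to $j$. So this graph has at least $\ell(d-1)-p$ edges. In the integer case its weights are at most $2n^7W$.

For each $S_j$ with at least two vertices, make its first and last vertices a demand. The chain $S_j$ is a shortest path for this demand, and we claim it is the only one.

Any shortest path for the demand expands to a shortest path in $G$, so its vertices lie on $P_j$ in order. If it enters a vertex $x\in S_j$ by an edge $yx$, then the shortest $y$–$x$ path in $G$ ends with an edge assigned to $j$. Thus $y$ is the predecessor of $x$ in $S_j$. Working backward from the last vertex proves the claim.

Every edge of the acyclic graph is therefore needed in a preserver. An acyclic bound $O(\Gamma(\ell^\lambda p^\mu+\ell))$, with $\lambda<1$ and $\Gamma\ge1$, now gives
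$$\ell d=O\big(p+\Gamma\ell+\Gamma\ell^\lambda p^\mu\big).$$
Substituting $d=m/(2n)$ and $\ell\ge m/(2p)$ yields
$$m=O\Big(n^{1/2}p+\Gamma n+\big(\Gamma\,n\,p^{1+\mu-\lambda}\big)^{1/(2-\lambda)}\Big).$$

For integer weights, take $\lambda=\mu=2/3$ and $\Gamma=\log^{4/3}(nW)$. For real weights, take $\lambda=4/5$, $\mu=3/5$ and $\Gamma=1$. When $p\le n$, the term $n^{1/2}p$ is absorbed and we obtain the two stated bounds. When $p>n$, both follow from the bound $O(np^{1/2})$ of [1]. ∎
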